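\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}

\def\demo{\noindent{\bf Proof. }}
\def\qed{\hspace*{\fill} $\square$\medskip}
\def\pp{{\mathbb P}}
\def\CC{{\mathbb C}}
\def\OO{{\mathcal O}}
\def\xx{{\bf x}}
\def\yy{{\bf y}}
\def\bt{{\bf t}}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\begin{center}
{\Large\sc The classification of homaloidal surfaces}
\footnotetext{2020 Mathematics Subject Classification. Primary 14E05, 14E07, 14J70; Secondary 14C30, 14J26.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
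\end{center}

\bigskip

\begin{abstract}
We classify the complex forms in four variables whose partial derivatives define a Cremona transformation, with no restriction on the degree, the singularities or the number of factors. Up to a change of coordinates, the reduced ones are the members of a single infinite family, $G(x,y)(xz+yw)+E(x,y)$, and eight sporadic forms of degrees three to five. This is the analogue in $\pp^3$ of Dolgachev's theorem on plane polar Cremona maps. The same method determines, for every $k\geq 1$, the irreducible surfaces of polar degree $k$ and degree greater than $5k+8$. All components of a homaloidal surface turn out to be rational. By contrast, we show that every variety is stably birational to an irreducible homaloidal hypersurface, and that irrational examples occur already in $\pp^4$.
\end{abstract}

\section*{Introduction}

The polar map of a form $f\in\CC[x_0,\ldots,x_n]$ is the rational map $\pp^n\dasharrow\pp^n$ given by its partial derivatives. Its degree, taken to be zero if the map is not dominant, is the {\em polar degree}. It depends only on the reduced hypersurface $X=V(f)$ (\cite{DP}) and will be written $\pol(f)$ or $\pol(X)$. Both $f$ and $X$ are called {\em homaloidal} if the polar map is birational. Dolgachev (\cite{Dol}) proved that there are just three homaloidal plane curves: a smooth conic, a triangle, and a smooth conic with one of its tangents. D\'oria, Hassanzadeh and Simis (\cite{DHS}) returned to this theorem with their syzygy criterion of birationality and reduced it to a local property of the gradient ideal.

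In $\pp^3$ the corresponding problem has remained open. Ciliberto, Russo and Simis (\cite{CRS}) found irreducible homaloidal surfaces of every degree $d\geq3$, so that no finite list is possible; see also \cite{DS} and \cite{Huh}. Classifications have been obtained under additional hypotheses: for unions of planes by Dolgachev, for isolated singularities by Huh (\cite{Huh}), and for cubics by Siersma and Tib\u{a}r (\cite{ST}).

The purpose of this work is to solve the problem in full. A reduced form in four variables is homaloidal if and only if, in suitable coordinates, it is either
$$G(x,y)\,(xz+yw)+E(x,y),$$
where $G\neq0$ and $E$ are binary forms of degrees $d-2$ and $d$, or one of eight sporadic forms. Only two of the latter are irreducible, namely the discriminant of the binary cubic and the most degenerate Steiner quartic
$$(xw-y^2)^2-x^3z.$$
In particular, every homaloidal surface of degree $d\geq 6$ has a line of multiplicity $d-1$.

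The base scheme of a polar map can be very complicated (see \cite[Section 3.2]{CRS}), and the proof makes no attempt to resolve it. It starts from the theorem of Dimca and Papadima that $\pol(X)$ is the second Betti number of the complement in $X$ of a general plane section. The new ingredient is to split this number according to the weights of the mixed Hodge structure. For an irreducible surface, weight three measures the difference between the sectional genus and the irregularity, and this leaves only scrolls and Steiner surfaces. On a scroll, weight two measures the curves along which distinct rulings meet. Neither count involves the analytic type of the singularities.

\medskip

There are two sections.

The first contains the classification. We begin with two ways of computing polar degrees, one for unions and one for hypersurfaces fibered over a projective space. Next come the weight estimates, which settle the irreducible case. The reducible case then follows by elementary projective geometry. The main results are Proposition~\ref{irreducible} and Theorem~\ref{main}.

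The second section goes beyond homaloidal surfaces. Theorem~\ref{anydegree} shows that the division into an explicit family and exceptions of bounded degree persists for irreducible surfaces of every polar degree. For hypersurfaces with isolated singularities, finiteness results of this kind were conjectured by Huh and proved in \cite{SST}. Theorem~\ref{universal} shows that in higher dimension homaloidal hypersurfaces realize every stable birational type. We end with an example showing that the hypothesis on the characteristic is needed.

\section{Homaloidal surfaces}

The ground field is $\CC$, except in Subsection~\ref{charp}. Hypersurfaces are reduced, planes count as cones, and cohomology has rational coefficients. The letter $H$ denotes a general hyperplane, and we write $Z^\circ=Z\setminus H$ for a closed subset $Z\subset\pp^n$.

\subsection{Prolegomenon: the polar degree as a Betti number}

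We use two known results.

\begin{Theorem}\label{known}
Let $X\subset\pp^n$ be a hypersurface.
\begin{enumerate}
\item[{\rm (i)}] {\rm (\cite[Section 1]{DP})} The variety $X^\circ$ has the homotopy type of a bouquet of $\pol(X)$ spheres of dimension $n-1$, and
$\pol(X)=(-1)^n\chi(\pp^n\setminus(X\cup H))$.
\item[{\rm (ii)}] {\rm (\cite{GN})} If $n\leq3$, then $\pol(X)=0$ if and only if $X$ is a cone.
\end{enumerate}
\end{Theorem}

The next lemma is a form of the formula for unions in \cite{FM}.

\begin{Lemma}\label{union}
Let $X',X''\subset\pp^3$ be surfaces without common components, and let $Z=X'\cap X''$. Then
$$\pol(X'\cup X'')=\pol(X')+\pol(X'')+b_1(Z^\circ).$$
If $b_1(Z^\circ)=0$, then $Z$ is a union of lines. If $b_1(Z^\circ)=1$, then $Z$ is a union of lines and at most one smooth conic.
\end{Lemma}
\demo By Theorem~\ref{known}, the affine parts of $X'$ and $X''$ have $H_1=0$. Also $H_2(Z^\circ)=0$, as $Z^\circ$ is an affine curve. The formula now follows from the Mayer--Vietoris sequence. The group $H^1(Z^\circ)$ surjects onto the first cohomology of the normalization of $Z^\circ$, where a component of degree $e$ has $e$ punctures. Hence $b_1(Z^\circ)\geq\sum(\deg\Gamma-1)$, the sum being over the components $\Gamma$ of $Z$.
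\qed

In particular, the polar degree cannot increase when components are discarded.

\begin{Lemma}\label{fibered}
Let $\xx=(x_0,\ldots,x_m)$, $\yy=(y_0,\ldots,y_m)$ and $\bt=(t_1,\ldots,t_r)$ be variables, with $m\geq1$ and $r\geq0$. Let $A_0,\ldots,A_m\in\CC[\xx]$ be forms of degree $a\geq1$ with no common zero in $\pp^m$, and set $u=\sum A_iy_i$. Let $F$ be a polynomial such that $f=F(\xx,\bt,u)$ is a nonzero form vanishing on $\{\xx=0\}$. For general $\xx$, let $Z_\xx\subset\CC^{r+1}$ be the zero set of $F(\xx,\cdot,\cdot)$.
\begin{enumerate}
\item[{\rm (i)}] If $r=0$ and $Z_\xx$ consists of $b$ points, then $\pol(f)=a^mb$.
\item[{\rm (ii)}] If $Z_\xx$ is a union of $r+1$ linearly independent hyperplanes through the origin, then $\pol(f)=a^m$.
\end{enumerate}
\end{Lemma}
\demo Here $n=2m+r+1$. Let $\xi\cdot\xx+\tau\cdot\bt+\eta\cdot\yy$ be an equation of $H$. We compute the Euler characteristic of $\pp^n\setminus(V(f)\cup H)$ by projecting to the space $\pp^m$ with coordinates $\xx$.

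Fix $\xx\neq0$. The fibers of $(\bt,\yy)\mapsto(\bt,u)$ are affine $m$-spaces on which $f$ is constant. If $\eta$ is not proportional to $(A_0(\xx),\ldots,A_m(\xx))$, then $H$ removes a hyperplane from each of them. Such a point $\xx$ contributes zero.

There remain $a^m$ points of $\pp^m$, each of them general. Each contributes the Euler characteristic of the complement in $\CC^{r+1}$ of $Z_\xx$ and a general affine hyperplane. In case (i) this is $-b$. In case (ii) it is $(-1)^{r+1}$, by Theorem~\ref{known} applied to the homaloidal form $x_0x_1\cdots x_{r+1}$. Since $n\equiv r+1 \pmod 2$, both assertions follow from Theorem~\ref{known}.
\qed

From now on $x,y,z,w$ are coordinates on $\pp^3$.

\begin{Definition}\rm
A surface in $\pp^3$ is {\sc axial of type} $(a,b)$ if, in suitable coordinates, its reduced equation is
$$F(x,\,y,\,A_0(x,y)z+A_1(x,y)w)=0,$$
where $A_0,A_1$ are coprime forms of degree $a\geq1$ and $F$ has degree $b\geq1$ in its last variable.
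\end{Definition}

Such a surface contains the line $x=y=0$. By Lemma~\ref{fibered} (i), its polar degree is $ab$. The axial surfaces of type $(1,1)$ are those with a reduced equation $G(x,y)(xz+yw)+E(x,y)$, where $G\neq0$.

\subsection{Irreducible surfaces}

Throughout this subsection $X\subset\pp^3$ is an irreducible surface of degree $d$ which is not a cone, and $k=\pol(X)$.

\subsubsection*{Weight three: the sectional genus}

Let $\nu:S\to X$ be a birational morphism from a smooth projective surface, and put $C=\nu^{-1}(H)$. This is a smooth irreducible curve; it is nef and $C^2=d$. Write $g$ for its genus and $q=h^1(\OO_S)$ for the irregularity.

Choose a closed subset $\Sigma\subset X$ of dimension at most one, outside which $\nu$ is bijective. Put $D=\nu^{-1}(\Sigma)$, $S^\circ=S\setminus C$ and $D^\circ=D\setminus C$. As $\nu$ is proper, it induces an isomorphism $H^*(X^\circ,\Sigma^\circ)\simeq H^*(S^\circ,D^\circ)$. Since $H^2(\Sigma^\circ)=0$, we obtain an exact sequence of mixed Hodge structures
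\begin{equation}\label{MV}
H^1(S^\circ)\oplus H^1(\Sigma^\circ)\to H^1(D^\circ)\to H^2(X^\circ)\to H^2(S^\circ)\to H^2(D^\circ).
\end{equation}
It remains exact on each graded piece $\Gr^W_i$ of the weight filtration (see \cite[Chapters 3 and 5]{PS}). Its middle term has dimension $k$.

\begin{Proposition}\label{weight3}
One has $k\geq2(g-q)\geq0$. If $g=q$, then either $X$ is covered by lines, or $X$ is a birational projection of the Veronese surface from a line disjoint from it.
\end{Proposition}
\demo The group $H^2(D^\circ)$ comes from the complete curves in $D^\circ$, so it is pure of weight two. Hence $\Gr^W_3H^2(X^\circ)$ surjects onto $\Gr^W_3H^2(S^\circ)$. By the Gysin sequence, the latter is the kernel of $H^1(C)(-1)\to H^3(S)$, which has dimension at least $2g-2q$. Thus $k\geq 2(g-q)$.

Since $C$ is nef and big, $H^1(\OO_S(-C))=0$. This gives $q\leq g$ and, by duality and adjunction,
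\begin{equation}\label{adjoint}
h^0(K_S+C)=h^0(K_S)+g-q.
\end{equation}

The case $g=q$ is classical (compare \cite{Zak}), but we include the argument. If $g=q=0$, then $h^0(\OO_S(C))=d+2$, so $|C|$ maps $S$ birationally onto a surface of degree $d$ in $\pp^{d+1}$. By del Pezzo's theorem (\cite{EH}), this surface is covered by lines or is the Veronese surface. The surface $X$ is its projection from a center disjoint from it.

Suppose that $g=q\geq1$. As $C$ moves, (\ref{adjoint}) forces $h^0(K_S)=0$. If $q\geq2$, then $\chi(\OO_S)<0$. If $q=1$, then $K_S\cdot C=-d<0$, so all plurigenera vanish. In both cases $S$ is birationally ruled (\cite[Theorems VI.17 and X.4]{Bea}). Thus there is a morphism $S\to B$ with connected fibers onto a curve of genus $q$, whose general fiber is rational.

The map $C\to B$ is nonconstant, and hence \'etale by the Hurwitz formula. The preimage of $C$ in the connected surface $S\times_BC$ is nef and big, so it is connected. But this preimage is $C\times_BC$, which has the diagonal as a connected component. Therefore $C\to B$ has degree one, and the general fiber of $S\to B$ is mapped onto a line.
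\qed

\subsubsection*{Weight two: scrolls}

Suppose that $X$ is covered by lines. Let $B$ be the normalization of an irreducible curve in the Grassmannian whose lines $L_t$, the {\em rulings}, cover $X$. We take for $S$ the tautological $\pp^1$-bundle over $B$. Then $\nu$ is birational, since only planes and quadrics are doubly ruled. It is finite, since $X$ is not a cone. A curve in $S$ is {\em horizontal} if it dominates $B$. A {\em directrix} is a line which meets all the rulings.

Take for $\Sigma$ the closure of the set of points with more than one preimage. Let $\Gamma\subset\Sigma$ be an irreducible curve of degree $e$. Let $m_1,\ldots,m_s$ be the degrees over $\Gamma$ of the irreducible curves in $\nu^{-1}(\Gamma)$, so that $m=\sum m_i\geq2$. Set
$$c(\Gamma)=\sum_{i=1}^s(m_ie-1)-(e-1)=(m-1)e-(s-1).$$
Since $s\leq m$, one has
\begin{equation}\label{cbounds}
c(\Gamma)\geq(m-1)(e-1)\ \mbox{ in general},\qquad c(\Gamma)=\sum_i(m_i-1)\ \mbox{ if } e=1.
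\end{equation}
For an irreducible curve of $X$ not contained in $\Sigma$, put $c(\Gamma)=0$.

\begin{Lemma}\label{scroll}
In this situation the following hold.
\begin{enumerate}
\item[{\rm (i)}] $\sum_\Gamma c(\Gamma)\leq k$.
\item[{\rm (ii)}] For general $t\in B$, the rulings meeting $L_t$ form a hyperplane section $\Theta_t$ of degree $d$ of the Pl\"ucker curve $B\to\pp^5$. The multiplicity of $t$ in $\Theta_t$ is $4$ if $X$ is the tangent surface of a curve, and $2$ otherwise.
\item[{\rm (iii)}] Let $L$ be a directrix. If the rulings in a general plane through $L$ all pass through one point of $L$, then $X$ is axial. Otherwise $D$ has a horizontal component whose image lies in no plane through $L$.
\end{enumerate}
\end{Lemma}
\demo (i) The surface $S^\circ$ is a bundle of affine lines over $B$, so $H^1(S^\circ)$ is pure of weight one. The part of weight two of (\ref{MV}) gives
$$k\geq\dim\Gr^W_2H^1(D^\circ)-\dim\Gr^W_2H^1(\Sigma^\circ).$$
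For an affine curve, each irreducible component contributes to $\dim\Gr^W_2H^1$ the number of punctures of its normalization, minus one. Now $\Gamma^\circ$ has $e$ punctures, and the curves above it have $m_ie$. So the right side is $\sum c(\Gamma)$.

(ii) The Pl\"ucker curve has degree $C^2=d$. Locally let $L_t$ be spanned by vectors $\gamma(t)$ and $\delta(t)$. Near $t$, the divisor $\Theta_t$ is defined by
$$\det(\gamma(t),\delta(t),\gamma(t+\varepsilon),\delta(t+\varepsilon))=\varepsilon^2\det(\gamma,\delta,\gamma',\delta')+\cdots.$$
The displayed coefficient vanishes identically exactly when $X$ is developable. In that case $X$, not being a cone, is the tangent surface of a nonplanar curve $\gamma$. Taking $\delta=\gamma'$, the expansion begins with $\frac1{12}\varepsilon^4\det(\gamma,\gamma',\gamma'',\gamma''')$, which is nonzero for general $t$.

(iii) Let $L=\{x=y=0\}$. In the first case, the common point is a rational function of the plane. We write it as $(0:0:A_1:-A_0)$, with $A_0,A_1\in\CC[x,y]$ coprime forms of the same degree. This degree is positive, as $X$ is not a cone. The affine cone over $X$ is stable under the additive group
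$$(x,y,z,w)\mapsto(x,\,y,\,z+\lambda A_1,\,w-\lambda A_0),$$
so its equation $f$ is invariant. Thus $f\in\CC(x,y)[u]$, where $u=A_0z+A_1w$. Since $u$ is primitive over $\CC[x,y]$, Gauss's lemma gives $f\in\CC[x,y,u]$.

In the second case, two rulings in a general plane through $L$ meet outside $L$. As the plane varies, their common point traces the image of the required component.
\qed

\subsubsection*{Steiner surfaces}

\begin{Lemma}\label{steiner}
Suppose that $X$ is a birational projection of the Veronese surface from a line disjoint from it. Then $k=1$ if and only if $X$ is projectively equivalent to $V((xw-y^2)^2-x^3z)$. The only line on the latter surface is $x=y=0$.
\end{Lemma}
\demo Take $S=\pp^2$, embedded as the symmetric $3\times3$ matrices of rank one. The center of projection is a pencil $\Lambda$ of symmetric matrices with no member of rank one.

Two distinct points of $S$ have the same image exactly when their chord meets $\Lambda$. The point of intersection is then a matrix of rank two whose column space is the line joining the two points in $\pp^2$. Conversely, the column space of a member of $\Lambda$ of rank two is a line mapped two-to-one onto a line of $X$. Distinct members give distinct lines of $\pp^2$, since otherwise $\Lambda$ would lie in the plane of a conic of the Veronese surface and would meet it.

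As $\nu$ is birational, $\Lambda$ therefore has finitely many singular members, say $r\in\{1,2,3\}$. We may take for $D$ the union of the $r$ corresponding lines, and $\Sigma=\nu(D)$. The images of these lines meet pairwise. They are distinct, because two conics of the Veronese surface span a $\pp^4$. Since $C$ is a smooth conic, $\chi(S^\circ)=1$, and so
$$k=\chi(X^\circ)-1=\chi(\Sigma^\circ)-\chi(D^\circ).$$
Each component of $D^\circ$ is a copy of $\CC^*$. For $r=1$ we get $k=1-0$. For $r=2$ we get $k=1-(-1)$. For $r=3$ we have $\chi(\Sigma^\circ)\geq0$ and $\chi(D^\circ)\leq-2$. Hence $k=1$ exactly when $r=1$.

When $r=1$, the determinant of the pencil has a triple root at a member of rank two. This is the Segre symbol $[3]$, and all such pencils are congruent by the classification of pencils of conics. So $X$ is unique up to a projectivity. The morphism
$$(s_0:s_1:s_2)\mapsto(s_0^2:s_0s_1:s_2^2:s_0s_2+s_1^2)$$
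is injective on $s_0\neq0$, so it has $r=1$, and its image is the stated quartic.

Finally, a plane curve of degree $e$ which is mapped onto a line is mapped with degree $2e$, so it lies in $D$. This proves the last assertion.
\qed

\subsubsection*{The irreducible case}

\begin{Proposition}\label{irreducible}
An irreducible homaloidal surface is either axial of type $(1,1)$, or the tangent surface of a twisted cubic, or the Steiner quartic of Lemma~{\rm\ref{steiner}}.
\end{Proposition}
\demo Let $k=1$. Proposition~\ref{weight3} gives $g=q$. By the same proposition and Lemma~\ref{steiner}, we may assume that $X$ is covered by lines.

We claim that every curve $\Gamma\subset\Sigma$ is a line. If $e\geq2$, then Lemma~\ref{scroll} (i) and (\ref{cbounds}) give $m=e=2$. Then $c(\Gamma)=3-s$, so $s=2$. The two curves above the conic $\Gamma$ are horizontal, because fibers are mapped onto lines. So the general ruling meets $\Gamma$ in two distinct points and lies in its plane. This is absurd, and the claim follows. Consequently, the image of any horizontal component of $D$ is a directrix.

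Suppose that $X$ has a directrix $L$. If $X$ were not axial, Lemma~\ref{scroll} (iii) would give a second directrix $L'$, skew to $L$. Let $a$ and $a'$ be the degrees of the maps $t\mapsto L_t\cap L$ and $t\mapsto L_t\cap L'$. By (\ref{cbounds}),
$$(a-1)+(a'-1)\leq c(L)+c(L')\leq1.$$
Exchanging $L$ and $L'$ if necessary, we may assume that $a'=1$. A plane through $L$ meets $L'$ in one point, so the general such plane contains just one ruling. Lemma~\ref{scroll} (iii) then shows that $X$ is axial after all. Its type is $(1,1)$, because $k=1$.

Suppose now that $X$ has no directrix; in particular, $d\neq2$. Then $D$ has no horizontal component, so the general ruling meets no other ruling. By Lemma~\ref{scroll} (ii), $X$ is the tangent surface of a nonplanar curve, $d=4$, and $\Theta_t=4t$. The divisors $4t$ are all linearly equivalent, so $B$ is rational.

Let $d_0$ be the degree of the nonplanar curve and $d_2$ the degree of its curve of osculating planes. Both are at least $3$. The Pl\"ucker formula (\cite[Chapter 2, Section 4]{GH}) reads $d_0-2d+d_2=-2-\beta$, where $\beta\geq0$ is the total ramification of the Pl\"ucker curve. Hence $d_0+d_2\leq6$, and $d_0=3$.
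\qed

\subsection{Statement and proof of the classification}

\begin{Theorem}\label{main}
A reduced form $f\in\CC[x,y,z,w]$ is homaloidal if and only if, up to a linear change of coordinates, it is one of the following.
\begin{enumerate}
\item[{\rm (a)}] $G(x,y)(xz+yw)+E(x,y)$, where $G\neq0$ and $E$ are binary forms of degrees $d-2$ and $d$, for some $d\geq2$.
\item[{\rm (b)}] One of the eight forms
$$\begin{array}{rlcrl}
(1)& xyzw, &\ & (5)& x(xz-y^2)(xw-y^2),\\[2pt]
(2)& w(xz-y^2), && (6)& y^2z^2-4xz^3-4y^3w-27x^2w^2+18xyzw,\\[2pt]
(3)& xw(xz-y^2), && (7)& (xw-y^2)^2-x^3z,\\[2pt]
(4)& (xz-y^2)(xw-y^2), && (8)& x\big((xw-y^2)^2-x^3z\big).
\end{array}$$
\end{enumerate}
An arbitrary form is homaloidal if and only if the product of its distinct irreducible factors is on this list.
\end{Theorem}
\demo The last assertion follows from Theorem~\ref{known}. Throughout the proof $X=V(f)$ and $L=\{x=y=0\}$.

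\medskip

{\sc Sufficiency.} The forms in (a) are homaloidal by Lemma~\ref{fibered}, and (7) is homaloidal by Lemma~\ref{steiner}. The polar map of (1) is the standard Cremona involution.

The form (6) defines the tangent surface of a twisted cubic, whose tangent lines are pairwise disjoint. So $\nu:S\to X$ is bijective and $\chi(X^\circ)=\chi(S^\circ)=2$, as required.

Each of (2), (3), (4) is a union of two cones, where for (3) we take $V(w)$ and $V(x(xz-y^2))$. The intersection is a smooth conic, together with a line meeting it in one point in cases (3) and (4). Its affine part has $b_1=1$, so Lemma~\ref{union} applies. Lastly, the plane $x=0$ meets (4) and (7) in $L$ only. By the same lemma, (5) and (8) are homaloidal.

\medskip

{\sc Necessity.} By Proposition~\ref{irreducible}, we may assume that $X$ is reducible. We shall repeatedly use that every line on an irreducible nonplanar cone passes through its vertex.

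\medskip

{\em Case 1: some component $X_0$ is not a cone.}

By Theorem~\ref{known} and Lemma~\ref{union}, $X_0$ is homaloidal and all other components are cones. Moreover, their union meets $X_0$ in a curve whose affine part has $b_1=0$. This curve is a union of lines.

We first observe that all tangent cones of $X_0$ are unions of planes. There are three possibilities for $X_0$.
\begin{itemize}
\item If $X_0$ is of type (a), then $\gcd(G,E)=1$, so $X_0$ is smooth outside $L$. Its tangent cone at $(0:0:z_0:w_0)$ is given by $G(x,y)(z_0x+w_0y)$.
\item If $X_0$ is (6), its singular points form one orbit of ${\rm SL}_2$. The tangent cone at $(0:0:0:1)$ is $x^2=0$.
\item If $X_0$ is (7), it is singular along $L$ only, and there the tangent cones are supported on $x=0$.
\end{itemize}

Let $K$ be another component. Suppose that it is nonplanar, with vertex $v$. Then $K\cap X_0$ consists of lines through $v$, so a general ruling of $K$ meets $X_0$ only at $v$. Its intersection multiplicity there is $\deg X_0$, which exceeds ${\rm mult}_vX_0$ because $X_0$ is not a cone. So $K$ lies in the tangent cone of $X_0$ at $v$, contradicting the observation. Thus $K$ is a plane which cuts $X_0$ in lines. If $X_0$ is a scroll, one of these lines must be a directrix, since $K$ meets every ruling and $X_0$ is not a cone.

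If $X_0$ is a smooth quadric, the planes cut out $i$ lines of one family and $j$ of the other. This curve has $b_1=(i-1)(j-1)$, so all the planes contain a common line of $X_0$. Choose coordinates in which this line is $L$ and $X_0=V(xz+yw)$. Then $f$ is of type (a).

If $X_0$ is of type (a) and of degree at least $3$, then $L$ is its only directrix. Indeed, a second directrix meeting $L$ would lie in a plane through $L$. A general ruling meets that plane only in a variable point of $L$, so this is impossible. A directrix skew to $L$ would lie on $X_0$ and be given by $z=\ell_1(x,y)$, $w=\ell_2(x,y)$. This would force $G$ to divide $E$, contrary to irreducibility. So all the planes contain $L$, and $f$ is again of type (a).

The surface (6) has no directrix, since projection from a directrix would be constant on the twisted cubic. So it does not occur as $X_0$.

If $X_0$ is (7), then $K\supset L$ by Lemma~\ref{steiner}. A plane $y=\lambda x$ cuts out the smooth conic $(w-\lambda^2x)^2=xz$. Hence $K=\{x=0\}$, and $f$ is (8).

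\medskip

{\em Case 2: all components are cones.}

If they are all planes, then $f$ is (1) by \cite[Corollary 4]{DP}. Otherwise fix a nonplanar component $K$, with vertex $v$. Let $Y$ be the union of the components which are cones with vertex $v$, including the planes through $v$. Let $Y'$ be the union of the remaining components. It is nonempty, because $X$ is not a cone.

We claim that a nonplanar component $K_1$ of $Y$ and a component $K'$ of $Y'$ cannot meet in lines only. This is clear if $K'$ is a plane, since then $v\notin K'$. If $K'$ is nonplanar with vertex $v'$, such an intersection could only be the line $vv'$. However, a general plane through $vv'$ contains a further ruling of each cone, and these two rulings meet outside $vv'$. This proves the claim.

By Lemma~\ref{union}, $Y\cap Y'$ therefore consists of lines and exactly one smooth conic $\Gamma$. This conic lies on every nonplanar component of $Y$ and on every component of $Y'$. It follows that $K$ is the quadric cone over $\Gamma$ and that the other components of $Y$ are planes. Each component of $Y'$ is either the plane of $\Gamma$ or a quadric cone over $\Gamma$. Choose coordinates so that $v=(0:0:0:1)$, the plane of $\Gamma$ is $w=0$, and $K=V(Q)$ with $Q\in\CC[x,y,z]$.

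Suppose that $Y'$ is the plane $w=0$. Then $Y\cap Y'$ is a plane curve formed by $\Gamma$ and some lines, and its affine part has $b_1=1$. The conic alone contributes one. A secant line, or two tangent lines, would create another cycle. So $f$ is (2) or (3).

Suppose instead that $Y'$ contains a quadric cone $K'=V(Q+w\ell)$, with $\ell$ linear. Then
$$K\cap K'=\Gamma\cup(K\cap\{\ell=0\}).$$
As $K'$ is singular, $\ell$ is not a multiple of $w$. As there is no second conic in $K\cap K'$, the plane $\ell=0$ passes through $v$, that is, $\ell\in\CC[x,y,z]$. The vanishing of the discriminant of $Q+w\ell$ now says that the line $\ell=0$ is tangent to $\Gamma$. We may thus take $Q=xz-y^2$ and $\ell=x$. After renaming $z+w$ as $w$, the surface $K\cup K'$ is (4).

This surface is already homaloidal, so any further component meets it in a curve whose affine part has $b_1=0$. Such a component cannot contain $\Gamma$, so it is a plane. It cuts both cones in lines, so it contains both vertices, and hence $L$. A plane $y=\lambda x$ cuts out the triangle
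$$x(z-\lambda^2x)(w-\lambda^2x)=0,$$
which has $b_1=1$. The only possibility left is the plane $x=0$. Thus $f$ is (4) or (5).
\qed

\begin{Corollary}\label{consequences}
Let $X=V(f)\subset\pp^3$ be a homaloidal surface of degree $d$.
\begin{enumerate}
\item[{\rm (i)}] If $d\geq6$, or if $X$ is irreducible and $d\geq5$, then $X$ has a line of multiplicity $d-1$.
\item[{\rm (ii)}] Every component of $X$ is rational.
\item[{\rm (iii)}] The partial derivatives of $f$ have a nonzero linear syzygy.
\end{enumerate}
\end{Corollary}
\demo The first two assertions are read off the list. For the third, the forms in (a) satisfy $yf_z-xf_w=0$. Each form in (b) is a semi-invariant of a two-dimensional diagonal torus, so it is fixed by a one-dimensional subtorus.
\qed

\begin{Remark}\rm
For $d=3$ the list reduces to $x(xz+yw)$, $x(xz+yw)+y^3$ and $w(xz-y^2)$, in agreement with \cite{ST}. The homaloidal surfaces of arbitrarily large degree found in \cite{CRS} belong to the family (a).
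\end{Remark}

\section{Complements on polar maps}

\subsection{Surfaces of arbitrary polar degree}

We need two further results on a smooth projective surface $S$ of irregularity $q$.
\begin{itemize}
\item (Xiao, \cite{Xiao}) If $S\to\pp^1$ is a fibration of genus $g\geq2$ which is not birationally a product, then $2q\leq g+1$.
\item (Hartshorne, \cite[Theorem 4.1]{Har}) Let $C\subset S$ be a smooth irreducible curve of genus $g$ with $C^2>4g+5$. Then there is a birational map from $S$ to a $\pp^1$-bundle which is an isomorphism near $C$ and takes $C$ to a section.
\end{itemize}

\begin{Theorem}\label{anydegree}
Let $X\subset\pp^3$ be an irreducible surface of degree $d$ and polar degree $k\geq1$. If $d>5k+8$, then $X$ is axial of some type $(a,b)$ with $ab=k$. Conversely, every axial surface of type $(a,b)$ has polar degree $ab$.
\end{Theorem}
\demo The converse was noted after the definition. Keeping the notation of the first section, we assume that $X$ is not axial and bound $d$.

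Suppose that $X$ is not covered by lines. If $g=q$, then $d=4$ by Proposition~\ref{weight3}. If $g>q$, the fibration given by a general pencil of plane sections is not birationally a product. Xiao's inequality and Proposition~\ref{weight3} then give
$$g\leq2(g-q)+1\leq k+1,$$
a bound which is trivial when $g\leq1$. By Hartshorne's theorem, $d=C^2\leq4g+5\leq4k+9$, since otherwise $X$ would be covered by lines.

Suppose now that $X$ is a scroll. We first show that
\begin{equation}\label{multisection}
d\leq\Delta\cdot C
\end{equation}
whenever $\Delta$ is a reduced union of horizontal curves meeting the general fiber in at least two points. After a base change of some degree $r$, the curve $\Delta$ splits into sections, two of which, $\sigma_1$ and $\sigma_2$, are distinct. The pulled back classes $C-\sigma_i$ are numerically multiples of a fiber, so their product is zero. Hence
$$rd=\sigma_1\cdot C+\sigma_2\cdot C-\sigma_1\cdot\sigma_2\leq r\,\Delta\cdot C,$$
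which proves (\ref{multisection}).

Next, (\ref{cbounds}) bounds the degrees of the curves in $D$. The whole preimage of a curve $\Gamma\subset\Sigma$ with $e\geq2$ has $C$-degree $me\leq4c(\Gamma)$. An irreducible curve above a line $\Gamma\subset X$ has $C$-degree at most $c(\Gamma)+1$.

If there is a directrix $L$, let $\Delta_0$ be the section of $S$ above $L$. Let $\Delta_1$ be the horizontal curve given by Lemma~\ref{scroll} (iii), with image $\Gamma\neq L$. Applying (\ref{multisection}) to $\Delta_0\cup\Delta_1$, and then Lemma~\ref{scroll} (i), we get
$$d\leq(c(L)+1)+(4c(\Gamma)+1)\leq4k+2.$$

If there is no directrix, let $\Delta$ be the union of the horizontal components of $D$. None of them is mapped onto a line, so $\Delta\cdot C\leq4k$. If $\Delta$ meets the general fiber at least twice, then $d\leq4k$ by (\ref{multisection}).

Otherwise $\Delta$ is empty or is a section. In the latter case its image $\Gamma$ has $m-1\leq c(\Gamma)\leq k$. In both cases, a general ruling $L_t$ meets at most $k$ other rulings $L_{t'}$. No ruling is a directrix, so for general $t$ these points $t'$ avoid any prescribed finite subset of $B$. In characteristic zero, outside a finite set of points, a hyperplane of $\pp^5$ not containing a given curve has contact at most $5$ with it. So each $t'$ has multiplicity at most $5$ in $\Theta_t$, and Lemma~\ref{scroll} (ii) gives $d\leq5k+4$.

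In every case $d\leq5k+8$.
\qed

\begin{Remark}\rm
The threshold has to grow at least linearly with $k$. For $d\geq3$, the irreducible surface $x^{d-1}z+y^d+x^{d-2}w^2=0$ contains no line outside the plane $x=0$, so it is not axial. Its polar degree is $d-1$, as one sees by solving for $w$, $y$ and $z$ in turn on the chart $x=1$.
\end{Remark}

\subsection{Irrational homaloidal hypersurfaces}

Corollary~\ref{consequences} (ii) has no counterpart in higher dimension.

\begin{Theorem}\label{universal}
Let $V$ be an irreducible variety of dimension $m\geq1$ with a dominant rational map of degree $r+1$ to $\pp^m$. Then $V\times\pp^{m+r}$ is birational to an irreducible homaloidal hypersurface in $\pp^{2m+r+1}$.
\end{Theorem}
\demo Let $\theta$ be a primitive element of $\CC(V)$ over $\CC(\pp^m)$. Consider the norm, for this extension, of the linear form
$$\frac{u}{x_0^2}+\theta\,\frac{t_1}{x_0}+\cdots+\theta^r\,\frac{t_r}{x_0}$$
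in the variables $\bt,u$. It is irreducible in $\CC(\xx)[\bt,u]$. By Vandermonde's determinant, its $r+1$ conjugate linear factors are independent. Multiply it by a homogeneous rational function of $\xx$ to obtain a polynomial $F(\xx,\bt,u)$ which is primitive over $\CC[\xx]$, and set
$$f=F(\xx,\,\bt,\,x_0y_0+\cdots+x_my_m).$$

This is a form, homogeneous of degree $r+1$ in $(\bt,\yy)$. Its total degree is at least $2(r+1)$, since $F$ involves $u^{r+1}$. Hence $f$ vanishes on $\{\xx=0\}$, and Lemma~\ref{fibered} (ii) shows that it is homaloidal.

Over $\CC(\xx)$, the linear forms $t_1,\ldots,t_r,\sum x_iy_i$ are independent, so $f$ is irreducible over that field. It is primitive over $\CC[\xx]$, since $F$ and $\sum x_iy_i$ are. Thus $f$ is irreducible. The generic fiber of $V(f)\dasharrow\pp^m$ is a union of distinct conjugate hyperplanes of an affine $(m+r+1)$-space. It is birational to one of them, regarded over its field of definition $\CC(V)$. So the function field of $V(f)$ is purely transcendental over $\CC(V)$, of transcendence degree $m+r$.
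\qed

\begin{Example}\rm
By Lemma~\ref{fibered} (ii), the irreducible quintic threefold
$$x_0(x_0y_0+x_1y_1)^2-x_1(x_0^2+x_1^2)\,t^2=0$$
in $\pp^4$ is homaloidal. It is birational to the product of $\pp^2$ with the elliptic curve $s^2=\lambda(1+\lambda^2)$. So $\pp^3$ is the last projective space in which all irreducible homaloidal hypersurfaces are rational.
\end{Example}

The hypersurfaces of Theorem~\ref{universal} are birationally ruled, which suggests the following.

\begin{Question}
Is every component of a homaloidal hypersurface uniruled?
\end{Question}

\subsection{Positive characteristic}\label{charp}

Unlike the criterion of \cite{DHS}, Theorem~\ref{main} depends on the characteristic. Bignalet-Cazalet (\cite{BC}) has shown that in positive characteristic there are homaloidal plane curves of arbitrarily large degree. Here is an irreducible example, which also yields surfaces outside our list.

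\begin{Example}\rm
Let the characteristic be an odd prime $p$, let $N$ be a positive multiple of $p$, and put $h=x^N(yz+x^2)+z^{N+2}$. This form is linear in $y$ with coprime coefficients, so it is irreducible. One has
$$\frac{h_x}{h_y}=\frac{2x}{z},\qquad \frac{h_z}{h_y}=\frac yz+2\Big(\frac zx\Big)^N,$$
so $h$ is homaloidal. The polar map $(wh_x:wh_y:wh_z:h)$ of $wh$ is then birational as well. The surface $V(wh)$ has an irreducible cone of degree $N+2$ as a component, so it does not appear in Theorem~\ref{main}.
\end{Example}

\begin{Question}
Does Theorem~{\rm\ref{main}} hold for forms of degree $d$ over an algebraically closed field of characteristic $p>d$?
\end{Question}

\end{document}
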